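# An absolute bound for the Mordell–Weil rank of elliptic Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic Calabi–Yau variety of any dimension has Mordell–Weil rank at most 34. The same holds for rationally connected elliptic varieties. For threefolds and fourfolds the bounds are 25 and 30. We also prove the conjecture of Grassi, Miranda, Paranjape, Srinivas and Weigand, which predicted a bound growing linearly with the dimension.

## 1. Introduction

We work over $\mathbb C$. A *Calabi–Yau variety* is a projective variety $X$ with canonical singularities, $K_X\equiv0$, and $H^p(X,\mathcal O_X)=0$ for $0<p<\dim X$.

### Known results

The maximal Mordell–Weil rank of an elliptic K3 surface is 18 [Cox]. In higher dimension, bounds were predicted in physics [LW, MRW, LO]. Grassi, Miranda, Paranjape, Srinivas and Weigand [GMPSW] proved the following bounds for fibrations $X\to B$ with nonzero discriminant divisor:

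- 28 for Calabi–Yau threefolds, and 18 if $B\ne\mathbb P^2$;
- 810 for threefolds of Kodaira dimension zero;
- 38 for fourfolds with $K_X\equiv 0$, under singularity and generality assumptions on the base.

In all dimensions they conjectured [GMPSW, §8] that
$$\operatorname{rk}\mathrm{MW}(X/B)\le 10(\dim F+1)-2\le 10\dim X-2, \tag{1}$$
where $F$ is the general fibre of a Mori fibre space obtained from $B$.

The recent survey [Lee] records 28 as the bound for Calabi–Yau threefolds. The largest known rank of such a threefold is 12 [Bu]. Boundedness theorems such as [BDS] concern one dimension at a time and are not effective. To my knowledge, no general explicit bound was known in any dimension greater than three.

### New results

Put $R(n)=9+10n-n^2$ for $1\le n\le5$, and $R(n)=34$ for $n\ge5$.

| $\dim X=n+1$ | 2 | 3 | 4 | 5 | $\ge 6$ |
|---|---|---|---|---|---|
| conjectured in [GMPSW] | 18 | 28 | 38 | 48 | $10\dim X-2$ |
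| $R(n)$ | 18 | 25 | 30 | 33 | 34 |

**Theorem A.** *Let $X$ be a Calabi–Yau variety, or a smooth projective rationally connected variety, of dimension $n+1\ge2$. Every elliptic fibration on $X$ has Mordell–Weil rank at most $R(n)\le 34$. The same bound holds for the Jacobian of every genus one fibration on $X$.*

**Theorem B.** *Let $X$ be projective with canonical singularities and $K_X\equiv0$. Let $X\to B$ be an elliptic fibration with a rational section, with $B$ normal and projective. Let $B\dashrightarrow B'$ be a birational map that extracts no divisor, and let $B'\to U$ be a klt Mori fibre space with general fibre $F$. Then*
$$\operatorname{rk}\mathrm{MW}(X/B)\le R(\dim F).$$

In the setting of [GMPSW], the minimal model program for $B$ produces such a $B'$. Since $R(d)\le10(d+1)-2$, Theorem B proves conjecture (1), with a strictly better bound when $\dim F>1$. It also replaces 810 by 25, and the conditional bound 38 by the unconditional bound 30.

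Both theorems follow from a statement about function fields. Let $K$ be the function field of a variety of dimension $n\ge1$, and let $E/K$ be an elliptic curve. We call $E$ *constant* if it is a base change of a curve over $\mathbb C$. Otherwise $E(K)$ is finitely generated, by the Lang–Néron theorem. A *total space* of $E$ is a smooth projective model of $K(E)$. We write $\kappa_\sigma$ for Nakayama's numerical dimension, and consider the following hypothesis.

> **(H)** A total space of $E$ is rationally dominated by a smooth projective variety $Y$ that is rationally connected or has $\kappa_\sigma(K_Y)=0$.

A resolution of a projective variety with canonical singularities and $K\equiv0$ has $\kappa_\sigma(K_Y)=0$.

**Theorem C.** *Let $E/K$ be non-constant and satisfy* (H). *Then at least one of the following holds.*

*(a) $\operatorname{rk}E(K)\le R(n)$, and $E$ together with all its $K$-points is defined over a subfield of $K$ of transcendence degree at most 10.*

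*(b) $E$ is a base change of the generic fibre of a Kummer fibration*
$$(A\times A')/\mu_m\to A'/\mu_m ,$$
*and $\operatorname{rk}E(K)\le2\dim A'$. Here $A$ is an elliptic curve, $m\in\{2,3,4,6\}$, $A'$ is an abelian variety with $m\le\dim A'\le n$, and $\mu_m$ acts by scalars.*

Case (b) cannot be omitted. If $A$ has complex multiplication, then $A^{n+1}/{\pm1}\to A^n/{\pm1}$ has rank $2n$. So for $n\ge17$, the maximal rank of a non-constant elliptic fibration on a canonical $(n+1)$-fold with $K\equiv0$ is exactly $2n$.

I do not claim that 34 is optimal in Theorem A. The optimal absolute constant lies between 18 and 34.

### Method

As in [GMPSW], we restrict to a curve in the base. We use the derivatives of the sections in all directions of the base, including those normal to the curve.

We first pass to the field generated by the sections, say of transcendence degree $n$. Multiplying Jacobian determinants of the sections by the cusp form $\Delta$ gives an effective divisor
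$$G\sim K_B+(11-n)L,$$
where $L$ is the Weierstrass line bundle. This is modelled on the classical holomorphic 11-form on $\overline M_{1,11}$. The main inequality is
$$\operatorname{rk}E(K)\le n-1+\deg\lceil\nu^*G\rceil$$
for every rational curve $\nu:\mathbb P^1\to B$ through a very general point. Its proof includes a variant of Manin's theorem of the kernel [Ma].

Curves of low degree may have to pass through the singularities of $B$, so we must control the round-up. We do this by strengthening, for Fano varieties, the optimal bend-and-break theorem of Jovinelly, Lehmann and Riedl [JLR].

## 2. Preliminaries

### 2.1. Weierstrass data

Write $E:y^2=x^3+fx+g$ with $f,g\in K$. On any normal projective model $B$ of $K$, put
$$M=-\sum_Z\min\Big(\frac{\operatorname{ord}_Zf}4,\frac{\operatorname{ord}_Zg}6\Big)Z,\qquad L=\lceil M\rceil,\qquad D=L-M=\sum_Z a_ZZ,$$
where $Z$ runs over the prime divisors. Either $a_Z=0$ or $\frac16\le a_Z<1$. These divisors are compatible with push-forward under birational maps that extract no divisor.

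We identify $\mathcal O_B(L)$ with the sheaf of invariant differentials on $E$ that is generated at each $Z$ by the differential $\varpi=dx/y$ of a minimal equation at $Z$. The tensor $\Delta=(4f^3+27g^2)(dx/y)^{12}$ does not depend on the equation. It is a section of $\mathcal O_B(12L)$, and
$$\operatorname{ord}_Z\Delta\ge1+2a_Z\quad\text{if $E$ has bad reduction at }Z. \tag{2}$$
This is clear if $a_Z=0$. Otherwise it follows from $\operatorname{ord}_Z\Delta\ge12a_Z$.

Let $\hat K/K$ be finite, and let $\hat Z$ be a place above $Z$ at which $E$ is semistable. Normalise its valuation to extend $\operatorname{ord}_Z$. A minimal differential at $\hat Z$ is then $\theta\varpi$, where $\operatorname{ord}\theta=a_Z$.

**Lemma 2.1.** *If $\beta\in\Omega^1_{K/\mathbb C}$ and $\theta\beta$ has at most a logarithmic pole at $\hat Z$, then $\beta$ has at most a logarithmic pole at $Z$.*

*Proof.* Take coordinates $t,t_2,\dots,t_n$ at a general point of $Z=\{t=0\}$. Then $dt/t,dt_2,\dots,dt_n$ is a basis of the logarithmic forms at both $Z$ and $\hat Z$. The coefficients of $\beta$ have integral order at least $-a_Z>-1$. ∎

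Call $B$ *good* if it is smooth and projective, $j:B\to\mathbb P^1$ is a morphism, and the zero locus of $\Delta$ has simple normal crossings. Every model is dominated by a good one. Over a good model, the minimal Weierstrass model $\pi:W\to B$ has rational Gorenstein, hence canonical, singularities [Na1, Cor. 2.4], and
$$K_W\sim\pi^*(K_B+L). \tag{3}$$

### 2.2. Choosing the base

We use the following known results.

1. The number $\kappa_\sigma$ is invariant under pull-back by surjective morphisms, and under adding an effective exceptional divisor to a birational pull-back. It does not decrease when a pseudoeffective divisor is added [Na2, Ch. V].
2. If $Y$ is smooth and projective and $K_Y$ is pseudoeffective, then every torsion-free quotient of $\Omega^1_Y$ has pseudoeffective determinant [CP].
3. Let $(B,\Lambda)$ be a projective $\mathbb Q$-factorial klt pair. If $K_B+\Lambda$ is not pseudoeffective, a minimal model program ends with a Mori fibre space [BCHM, Cor. 1.3.3]. If $\kappa_\sigma(K_B+\Lambda)=0$, there is a minimal model, and on it $K+\Lambda\equiv0$ [Dr, Go].

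**Proposition 2.2.** *Assume* (H). *Then $K$ has a normal $\mathbb Q$-factorial projective model $B$, with a divisor $\Lambda\ge D$ satisfying $\Lambda\sim_{\mathbb Q}L$, of one of the following types.*

*(I) There is a Mori fibre space $B\to U$ with $-K_B$ ample over $U$ and $L\equiv_U-\lambda K_B$, where $0\le\lambda\le1$.*

*(II) $K_B\equiv L\equiv0$, $D=0$, and $j$ is constant.*

*Proof.* Let $X$ be a total space. We may assume that the map $\phi:Y\to X$ in (H) is a morphism. If $Y$ is rationally connected, then $K_X$ is not pseudoeffective. Otherwise, apply result 2 to the quotient of $\Omega^1_Y$ by the saturation of $\phi^*\Omega^1_X$. It shows that $K_Y-\phi^*K_X$ is pseudoeffective.

Thus $K_X$ either is not pseudoeffective or has $\kappa_\sigma=0$. By (3), the same holds for $K_B+L$ on a good model.

On this model $\mathcal O(12M)$ is generated by $f^3$ and $g^2$. Let $\Lambda$ be $D$ plus one twelfth of a general member of $|12M|$. Then $(B,\Lambda)$ is klt and $\Lambda\sim_{\mathbb Q}L$. Apply result 3, keeping the same names for the pushed-forward divisors.

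Suppose we reach a Mori fibre space. Then $-(K_B+\Lambda)$ is relatively ample, and the effective divisor $\Lambda$ is relatively nef because $\rho(B/U)=1$. This gives (I).

Suppose we reach $K_B+\Lambda\equiv0$. If $\Lambda\ne0$, a further $K_B$-minimal model program gives (I) with $\lambda=1$. If $\Lambda=0$, then $D=0$ and $M\equiv0$. The sections $f^3,g^2$ of $\mathcal O(12M)$ are then linearly dependent, so $j$ is constant. This is (II). ∎

### 2.3. Passing to the field generated by the sections

Let $E$ be non-constant of rank $r\ge1$. Choose independent points $P_i=(x_i,y_i)$, $1\le i\le r$. Replacing $P_1$ by a multiple, we may assume $x_1y_1\neq0$. There is a unique rescaling of the equation for which $x_1=y_1$. After making it, put
$$K_0=\mathbb C(f,g,x_1,y_1,\dots,x_r,y_r).$$

The same equation defines a curve $E_0/K_0$. It is non-constant and has rank $r$, and every point of $E(K)$ is algebraic over $K_0$. If $E$ satisfies (H), so does $E_0$.

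Call $(E;P_1,\dots,P_r)$ *primitive* if $K=K_0$. The normalised coordinates depend only on the isomorphism class of a pointed curve. So in the primitive case, the pointed fibres $(E_b;P_1(b),\dots,P_r(b))$ are pairwise non-isomorphic for $b$ in a dense open subset of $B$.

**Lemma 2.3.** *Assume primitivity. Let $b\in B$ be very general, let $\nu:\mathbb P^1\to B$ be non-constant with $\nu(0)=b$, and let $\hat C\to\mathbb P^1$ be a Galois cover. A non-torsion point of $E(K)$ restricts to a non-torsion point over $\mathbb C(\hat C)$. If $E$ becomes constant over $\mathbb C(\hat C)$, the restricted point is non-constant.*

*Proof.* Since $E(K)$ is countable, specialisation at $b$ is defined and injective. This proves the first statement.

The curve $\nu^*E$ is non-constant. Otherwise its points would be maps from $\mathbb P^1$ to a fixed elliptic curve, hence constant, and the pointed fibres along $\nu$ would all be isomorphic.

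Hence, if $\nu^*E$ becomes a constant curve $A$ over $\hat C$, it is the twist of $A$ by a nontrivial homomorphism to $\operatorname{Aut}(A)$. A constant point defined over $\mathbb C(\mathbb P^1)$ is fixed by a nontrivial automorphism of $A$, so it is torsion. ∎

## 3. Bend-and-break with rounding

**Proposition 3.1.** *Let $F$ be a normal projective variety of dimension $d\ge1$ with $-K_F$ ample and $\mathbb Q$-Cartier. Let $G$ be an effective, integral, $\mathbb Q$-Cartier Weil divisor with $G\equiv-cK_F$. Let $\ell\ge c(d+1)$ be an integer. For general $b\in F$ there is a non-constant map $\nu:\mathbb P^1\to F$ with $\nu(0)=b$ and*
$$\deg\lceil\nu^*G\rceil\le\ell .$$

Without the round-up this follows from [JLR]. The idea in Step 2, of breaking off $k$ trees from a $k$-dimensional family, is theirs.

*Proof.* If $c=0$, then $G=0$ and the claim is that $F$ is uniruled [MM]. Assume $c>0$. Choose $m$ such that $mG$ is very ample, and use it to embed $F\subset\mathbb P^N$.

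**Step 1: reduction to positive characteristic.** Consider the non-constant maps $\nu$ with $\nu(0)\notin G$ and $\deg\lceil\nu^*G\rceil\le\ell$. They have degree at most $m\ell$, and the inequality depends only on the multiplicities of the roots of the binary form defining $\nu^*(mG)$. So these maps form a constructible subset of a scheme of finite type.

It therefore suffices to find, for each dense open set $F^\circ\subset F_{\rm reg}\setminus G$, one such map with $\nu(0)\in F^\circ$.

Choose a smooth complete intersection curve $\Gamma\subset F_{\rm reg}$ meeting $F^\circ$, and let $\gamma$ be its genus. Spread all the data out over a finitely generated subring of $\mathbb C$. The constructibility above also holds over this ring. By Chevalley's theorem, it suffices to find $\nu$ over the algebraic closure of the residue field at a general closed point. We now work over such a field.

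**Step 2: a tree of degree at most $\ell$.** Composing with a power of Frobenius gives a map $h:\Gamma\to F_{\rm reg}$ with $a=\deg h^*(-K_F)$ as large as we wish. Put $k=\lfloor a/(d+1)\rfloor-\gamma$. Take $a$ so large that $k>0$ and
$$ca/k<\ell+1/m. \tag{4}$$

Choose distinct points $p_1,\dots,p_k\in h^{-1}(F^\circ)$. The scheme of maps $\Gamma\to F_{\rm reg}$ that agree with $h$ at the $p_i$ has dimension at least $a+d(1-\gamma)-dk$ at $h$ [Ko, II.1.7]. Requiring the pull-back of $\mathcal O(1)$ to be isomorphic to $h^*\mathcal O(1)$ lowers the dimension by at most $\gamma$. This leaves an irreducible family of dimension at least $k$. It maps injectively to
$$\mathbb P\big(H^0(\Gamma,h^*\mathcal O(1))^{\oplus(N+1)}\big).$$

For every tuple $s$ in the closure of its image, the vector $s(p_i)$ lies on the fixed line representing $h(p_i)$. On this closure, $s(p_i)=0$ is therefore a single linear condition. Hence some $s$ in the closure vanishes at all $k$ points.

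Approach $s$ along a smooth pointed curve $(T,0)$. We obtain a rational map $\Gamma\times T\dashrightarrow F$ that sends $\Gamma\times(T\setminus 0)$ into $F_{\rm reg}$ and sends $\{p_i\}\times(T\setminus0)$ to $h(p_i)$. The common zeros of its defining sections form a finite set containing each $(p_i,0)$. The map is therefore undefined at these points.

Resolve it by point blow-ups to a morphism $\Phi:\Sigma\to F$. The fibre $\Sigma_0$ has simple normal crossing support, and its dual graph is a tree. We have $\Phi^*G\cdot\Sigma_0=ca$, and $m\Phi^*G$ is nef and Cartier. By (4) there is an index $i$ such that the part $R$ of $\Sigma_0$ over $(p_i,0)$, taken with its multiplicities, satisfies
$$\Phi^*G\cdot R\le\ell .$$

The curve $R$ is connected, is not contracted by $\Phi$, and has $h(p_i)$ in its image. So it has a non-contracted component $C\cong\mathbb P^1$ whose image contains $h(p_i)$. Put $\nu=\Phi|_C$, parametrised so that $\nu(0)=h(p_i)$. Note that $C$ is not a component of $\Phi^*G$.

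**Step 3: rounding.** Let $\mu$ be the multiplicity of $C$ in $\Sigma_0$. The other components of $\Sigma_0$ form disjoint connected branches $R_0,\dots,R_t$, taken with their multiplicities and attached to $C$ at points $z_0,\dots,z_t$. Let $R_0$ be the branch containing the strict transform of $\Gamma\times\{0\}$. Then $R_1,\dots,R_t\subset R$.

Since $G$ is Cartier on $F_{\rm reg}$, the divisor $\Phi^*G$ is integral away from $\Sigma_0$. Let $\varepsilon_l$ be its coefficient along the component of $R_l$ that meets $C$. The coefficient of $\nu^*G$ at $z_l$ is congruent to $\varepsilon_l$ modulo $\mathbb Z$, and all its other coefficients are integers.

Let $G_l$ be the part of $\Phi^*G$ supported on $R_l$. Then
$$0=G_l\cdot\Sigma_0=G_l\cdot R_l+\mu\varepsilon_l .$$
All other components of $\Phi^*G$ that meet $R_l$ have integral coefficients. Thus $\Phi^*G\cdot R_l$ is congruent to $-\mu\varepsilon_l$ modulo $\mathbb Z$. It is nonnegative, so
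$$\Phi^*G\cdot R_l\ge\lceil\mu\varepsilon_l\rceil-\mu\varepsilon_l .$$

Rounding up at $z_0$ adds less than 1. Since $\nu^*G$ is effective,
$$\deg\lceil\nu^*G\rceil\le\deg\lceil\mu\nu^*G\rceil<\Phi^*G\cdot\Big(\mu C+\sum_{l\ge1}R_l\Big)+1\le\ell+1 .$$
The left side is an integer, so it is at most $\ell$. ∎

## 4. Non-constant $j$-invariant

**Proposition 4.1.** *Let $(E;P_1,\dots,P_r)$ be primitive over a field $K$ of transcendence degree $n$. Assume* (H), *and that $j$ is non-constant. Then $n\le10$ and $r\le9+10n-n^2$.*

Throughout this section $B$ is a model from Proposition 2.2. It is necessarily of type (I).

### 4.1. The bundle of derivatives

Let $S\to X(3)$ be the elliptic modular surface of level 3. It is smooth, has four singular fibres of type $I_3$, and carries an action of $\mathrm{SL}_2(\mathbb F_3)$. We write $\omega$ for the Hodge bundle on $X(3)$ and for its pull-backs.

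Put $\mathcal W_S=\Omega^1_S(\log)\otimes\omega^{-1}$, with logarithmic poles along the singular fibres. The Kodaira–Spencer isomorphism $\Omega^1_{X(3)}(\log\text{cusps})\cong\omega^2$ gives an equivariant exact sequence
$$0\to\omega\to\mathcal W_S\to\mathcal O_S\to0 .$$

Let $\hat K=K(E[3])$, with Galois group $\Pi\subset\mathrm{SL}_2(\mathbb F_3)$. Choose a smooth projective model $\hat B$ of $\hat K$ with an action of $\Pi$ and an invariant morphism $p:\hat B\to B$. We may assume that the $P_i$ define equivariant morphisms $\varphi_i:\hat B\to S$.

In $\bigoplus_i\varphi_i^*\mathcal W_S$, identify the $r$ copies of $\omega$. This gives an equivariant extension
$$0\to\omega\to\mathcal W\to V\otimes\mathcal O_{\hat B}\to0,$$
where $V=\mathbb C^r$ has the trivial action. Pull-back of differential forms gives an equivariant map
$$\delta:\mathcal W\to\Omega^1_{\hat K/\mathbb C}\otimes\omega^{-1}.$$
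Its values have at most logarithmic poles along every divisor, and are regular wherever $j$ is finite.

Where $j$ is finite, $\delta$ is, up to the twist by $\omega^{-1}$, the codifferential of the map from $\hat B$ to the $r$-th fibre power of $S$. By primitivity this map is generically finite onto its image. So $\delta$ has generic rank $n$.

After an equivariant modification of $\hat B$, we may assume that
$$\mathcal A=\operatorname{im}\delta$$
is locally free of rank $n$. Since $j$ is non-constant, $\omega\to\mathcal A$ is injective as a map of sheaves. Its cokernel is generated by $V$. Put
$$\mathcal N=\det\mathcal A\otimes\omega^{-1}.$$

**Lemma 4.2.** *The line bundle $\mathcal N$ is nef.*

*Proof.* Let $\Gamma$ be the normalisation of a curve in $\hat B$. If $\omega|_\Gamma\to\mathcal A|_\Gamma$ is nonzero, its cokernel is globally generated. The degree of the cokernel, which equals $\deg\mathcal N|_\Gamma$, is then nonnegative.

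Suppose the map is zero. Then $\mathcal A|_\Gamma$ is a quotient of $V\otimes\mathcal O_\Gamma$, so it has nonnegative degree. Moreover $\Gamma\to X(3)$ is constant: otherwise its differential, and hence $\delta|_\omega$, would be nonzero at a general point of $\Gamma$. So $\deg\omega|_\Gamma=0$. ∎

Choose $v_1,\dots,v_{n-1}\in V$ that are generically independent in $\mathcal A/\omega$. Wedging their local lifts with the map $\omega\to\mathcal A$ gives a nonzero invariant section $s$ of $\mathcal N$. Let $N$ be its divisor.

The product $\Delta s$ is an invariant rational section of $\Omega^n_{\hat B}\otimes\omega^{11-n}$. It is therefore a rational section of $\mathcal O_B(K_B+(11-n)L)$. Let $G$ be its divisor. This is an integral Weil divisor on $B$, and
$$G\sim K_B+(11-n)L. \tag{5}$$

**Lemma 4.3.** *We have $0\le N\le p^*G$. In particular $G$ is effective.*

*Proof.* First let $\hat Z\subset\hat B$ be a prime divisor dominating a prime divisor $Z\subset B$. We claim that, at $\hat Z$,
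$$\Delta\cdot\mathcal N\subset p^*\mathcal O_B(K_B+(11-n)L). \tag{6}$$
If $E$ has good reduction at $Z$, then $\hat K/K$ is unramified there and $\delta$ is regular, so (6) holds.

Suppose $E$ has bad reduction at $Z$, and use the notation $t,\varpi,\theta$ of §2.1. Over the integral closure of $\mathcal O_{B,Z}$ in $\hat K$, lift a basis of $V$ to $\mathcal W$ and average the lifts over $\Pi$. Their images under $\delta$ are invariant, so they have the form $\beta_i\otimes\varpi^{-1}$ with $\beta_i\in\Omega^1_{K/\mathbb C}$. As $\theta\varpi$ generates $\omega$, the forms $\theta\beta_i$ are logarithmic. By Lemma 2.1, so are the $\beta_i$.

At $\hat Z$, the bundle $\mathcal A$ is generated by these elements and one generator of the image of $\omega$. The latter lies in $\theta^{-1}\Omega^1(\log\hat Z)\otimes\varpi^{-1}$, and it occurs at most once in a nonzero wedge of generators. Hence
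$$\mathcal N\subset\theta^{-2}t^{-1}\,\mathcal O_{\hat B,\hat Z}\cdot(dt\wedge dt_2\wedge\dots\wedge dt_n)\otimes\varpi^{-n-1}.$$
Now (2) gives (6).

Thus $p^*G-N$ has nonnegative coefficient along every divisor not contracted by $p$. Its negative is $p$-nef by Lemma 4.2. The negativity lemma [KM, Lemma 3.39], applied to the birational part of the Stein factorisation of $p$, gives $p^*G-N\ge0$. ∎

### 4.2. Restriction to a rational curve

Let $b\in B$ be very general. In particular $b\notin G$, and $p$ is an étale $\Pi$-cover near $b$. Let $\nu:\mathbb P^1\to B$ be non-constant with $\nu(0)=b$.

There are a Galois cover $h:\hat C\to\mathbb P^1$, with group $H\subset\Pi$, and an $H$-equivariant lift $\hat\nu:\hat C\to\hat B$. By Lemma 4.3, $s$ does not vanish above $b$. So $\hat\nu^*\omega\to\hat\nu^*\mathcal A$ is injective. Let $\mathcal Q$ be its cokernel. This sheaf has rank $n-1$ and may have torsion.

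**Lemma 4.4.** *The map $V\to H^0(\hat C,\mathcal Q)^H$ is injective.*

*Proof.* Let $\Sigma\to\hat C$ be the minimal resolution of the pull-back of $S$. It is a semistable elliptic surface. From an element of the kernel we will construct a relation between the $P_i$ in $\mathrm{NS}(\Sigma)\otimes\mathbb C$.

*Local frames.* Over a small disc in $\hat C$, write the smooth fibres as $\mathbb C^*/q^{\mathbb Z}$, with $q=e^{2\pi i\tau}$ and fibre coordinate $u=e^{2\pi iz}$. Near a singular fibre we use the Tate uniformisation. There $\Sigma$ is the quotient, by $u\mapsto qu$, of a smooth surface whose central fibre is a reduced infinite chain of rational curves.

Represent $P_i$ by $u=u_i=e^{2\pi iz_i}$. The function $u_i$ is meromorphic on the disc, and is a unit away from the singular fibre.

The forms $d\log q$ and $d\log u$ are a frame of $\Omega^1_S(\log)$, including along the singular fibres. Trivialise $\omega$ by $du/u$. We obtain a frame $e_0,e_1,\dots,e_r$ of $\hat\nu^*\mathcal W$, in which $e_0$ generates $\omega$ and the other $e_i$ lift the standard basis of $V$. The map $\delta$, followed by restriction of forms to $\hat C$, sends
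$$e_0\mapsto d\log q,\qquad e_i\mapsto d\log u_i .$$

Put
$$\Theta(u)=(1-u)\prod_{k\ge1}(1-q^ku)(1-q^k/u),$$
so that $\Theta(qu)=-u^{-1}\Theta(u)$. On the smooth fibres consider the meromorphic differentials
$$\rho_0=\frac{du}u,\qquad\rho_i=d_u\log\frac{\Theta(u/u_i)}{\Theta(u)} .$$

The linear map $e_i\mapsto\rho_i$ $(0\le i\le r)$ does not depend on the choices made. There are two changes to check.

- Replacing $u_i$ by $qu_i$ replaces $e_i$ by $e_i+e_0$, and $\rho_i$ by $\rho_i+\rho_0$.
- Replace $(\tau,z)$ by $((a\tau+b)/J,\ z/J)$, where $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ and $J=c\tau+d$. Differentiation gives
$$e_0'=J^{-1}e_0,\qquad e_i'=e_i-cz_iJ^{-1}e_0 .$$
The $\rho_i$ obey the same formulas. Indeed, up to a factor independent of $z$, the function $\Theta(e^{2\pi iz})$ equals $e^{\pi iz}\vartheta_1(z,\tau)$. Up to another such factor, the substitution multiplies $\vartheta_1$ by $e^{\pi icz^2/J}$.

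*A logarithmic form.* Suppose $\xi=(\xi_i)\in V$ maps to zero in $\mathcal Q$. Locally, $\xi$ has a unique lift to $\hat\nu^*\mathcal W$ that maps to zero in $\hat\nu^*\mathcal A$. By uniqueness these lifts glue to a global section $\tilde\xi$.

In a local frame, write $\tilde\xi=\sum\xi_ie_i-we_0$ with $w$ holomorphic. Then
$$\sum_i\xi_i\,d\log u_i=w\,d\log q . \tag{7}$$
Using total differentials on the surface, define
$$\psi=\sum_i\xi_i\,d\log\frac{\Theta(u/u_i)}{\Theta(u)}-w\,d\log u .$$
Under $u\mapsto qu$, this form changes by $\sum\xi_i\,d\log u_i-w\,d\log q$, which vanishes by (7). So $\psi$ is a meromorphic form on the part of $\Sigma$ over the disc.

Locally, $\psi$ is a holomorphic form plus a constant linear combination of logarithmic differentials of meromorphic functions. This is clear near smooth fibres. Near a singular fibre $\{t=0\}$, the function $u$ and the theta quotients are meromorphic on the uniformising surface. The remaining term $(w-w(0))\,d\log u$ is holomorphic, because the divisor of $u$ is supported on $\{t=0\}$.

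The residue divisor of $\psi$ is therefore $\sum\xi_i(P_i-O)$ plus a complex combination of components of singular fibres. Here $O$ is the zero section.

*Conclusion.* Cover $\hat C$ by such discs, with no singular fibre over any overlap. The residues of the resulting forms $\psi_\alpha$ define a divisor $Z$ on $\Sigma$ with complex coefficients. Up to a nonzero constant, the cocycle $(\psi_\alpha-\psi_\beta)$ represents $c_1(Z)\in H^1(\Sigma,\Omega^1_\Sigma)$.

The restriction of $\psi_\alpha$ to a smooth fibre is the image of $\tilde\xi$ under $e_i\mapsto\rho_i$, so it does not depend on $\alpha$. Thus $\psi_\alpha-\psi_\beta$ is holomorphic and vanishes on the fibres. It is therefore pulled back from $\hat C$. Hence $c_1(Z)$ is a multiple of the fibre class.

It follows that $\sum\xi_iP_i$ vanishes in $\mathrm{NS}(\Sigma)\otimes\mathbb C$ modulo $O$ and the vertical classes. By the Shioda–Tate theorem this quotient is $\mathrm{MW}(\Sigma/\hat C)\otimes\mathbb C$, where one first divides by the constant sections if $\Sigma$ is a product. By Lemma 2.3, the $P_i$ are independent in it. So $\xi=0$. ∎

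**Lemma 4.5.** *We have $r\le n-1+\deg\lceil\nu^*G\rceil$.*

*Proof.* The zero divisor of $\hat\nu^*\omega\to\hat\nu^*\mathcal A$ is $H$-invariant. Write it as $h^*T$, where $T=\sum T_x\,x$ is an effective $\mathbb Q$-divisor on $\mathbb P^1$. The torsion subsheaf of $\mathcal Q$ is
$$\mathcal T=(\hat\nu^*\omega)(h^*T)/\hat\nu^*\omega .$$

The bundle $\mathcal Q/\mathcal T$ is an equivariant quotient of $V\otimes\mathcal O_{\hat C}$, so its classifying map to the Grassmannian factors through $h$. Thus $\mathcal Q/\mathcal T=h^*\mathcal F$, where $\mathcal F$ is a rank $n-1$ bundle on $\mathbb P^1$ generated by $V$. In particular
$$h^0(\mathcal F)=n-1+\deg\mathcal F .$$

Let $N_0$ be the divisor of the section $v_1\wedge\dots\wedge v_{n-1}$ of $\det\mathcal F$. Then $\hat\nu^*N=h^*(N_0+T)$, so Lemma 4.3 gives
$$N_0+T\le\nu^*G. \tag{8}$$

We now count the invariant sections of $\mathcal T$. Let $\hat x$ lie over a point $x$ with $T_x>0$. Its stabiliser is cyclic, say of order $e$, and acts on the cotangent line at $\hat x$ by a faithful character $\chi$. The module $\mathcal T_{\hat x}$ is cyclic of length $eT_x$.

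Since $\mathcal Q/\mathcal T$ is locally free, the fibre of $\mathcal T$ at $\hat x$ injects into the fibre of $\mathcal Q$. The latter is a quotient of $V$, so the stabiliser acts trivially on it. The composition factors of $\mathcal T_{\hat x}$ therefore have characters $\chi^i$ for $0\le i<eT_x$. Exactly $\lceil T_x\rceil$ of these are trivial. Hence $\dim H^0(\mathcal T)^H=\deg\lceil T\rceil$.

By Lemma 4.4, the kernel of $V\to H^0(\mathcal F)$ injects into $H^0(\mathcal T)^H$. As $N_0$ is integral, (8) gives
$$r\le n-1+\deg N_0+\deg\lceil T\rceil=n-1+\deg\lceil N_0+T\rceil\le n-1+\deg\lceil\nu^*G\rceil .\qquad∎$$

*Proof of Proposition 4.1.* Let $F$ be a very general fibre of $B\to U$, of dimension $d\le n$. It is normal and meets the singular locus of $B$ in codimension at least two. So $K_F=K_B|_F$, and $G|_F$ is an effective integral Weil divisor. By (5),
$$G|_F\equiv-cK_F,\qquad c=(11-n)\lambda-1 .$$

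Effectivity gives $c\ge0$. Since $0\le\lambda\le1$, we get $n\le10$ and $c\le10-n$.

Apply Proposition 3.1 with $\ell=(10-n)(n+1)$, at a point of $F$ that is very general in $B$. Lemma 4.5 gives
$$r\le n-1+(10-n)(n+1)=9+10n-n^2 .\qquad∎$$

## 5. Constant $j$-invariant

**Proposition 5.1.** *Let $(E;P_1,\dots,P_r)$ be primitive over a field $K$ of transcendence degree $n$. Assume* (H), *that $E$ is non-constant, and that $j$ is constant. Then one of the following holds.*

*(i) $n\le5$ and $r\le10+10n-2n^2$.*

*(ii) $r\le2n$, and $E$ is a base change of the generic fibre of a fibration $(A\times A')/\mu_m\to A'/\mu_m$, where $A'$ is an abelian variety of dimension $n$ and the action is by scalars.*

*Proof.* The curve $E$ is the twist of a complex elliptic curve $A$ by a cyclic extension $\hat K/K$ with group $\mu_m\subset\operatorname{Aut}(A)$, where $m\in\{2,3,4,6\}$. Let $\hat B$ be a smooth projective equivariant model of $\hat K$. Then $E(K)$ is the group of equivariant morphisms $\hat B\to A$. The constant ones are exactly the torsion points.

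Let $dz$ be a nonzero holomorphic form on $A$. Let $V\subset H^0(\hat B,\Omega^1)$ be the span of the forms $P_i^*dz$, and put $k=\dim V$. Let $A'\subset A^r$ be the image of $\operatorname{Alb}(\hat B)$ under $(P_1,\dots,P_r)$. Then $V\cong H^0(A',\Omega^1)$, so $\dim A'=k$.

The $P_i$ give $r$ independent elements of $\operatorname{Hom}(A',A)$, and hence
$$r\le2k. \tag{9}$$

By primitivity, $\hat B\to A^r$ is generically finite onto its image. So $V$ spans $\Omega^1_{\hat K/\mathbb C}$ over $\hat K$. This defines a rational Gauss map $\Psi$ from $\hat B$ to the Grassmannian of $n$-dimensional quotients of $V$. Since $\mu_m$ acts on $V$ by scalars, $\Psi$ descends to the model $B$ of Proposition 2.2.

For $\alpha\in V$, the tensor $\alpha\otimes(dz)^{-1}$ is invariant. At a prime divisor $Z\subset B$, write it as $\beta\otimes\varpi^{-1}$. By Lemma 2.1, $\beta$ is logarithmic. If $a_Z=0$, then $E$ has good reduction and $\hat K/K$ is unramified at $Z$, so $\beta$ is regular.

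Taking $n$-fold wedges, we see that the Plücker coordinates of $\Psi$ are sections of
$$\mathcal O_B(K_B+D_{\rm red}-nL).$$
Let $G\ge0$ be the divisor of a nonzero Plücker coordinate.

**Suppose $B$ is of type (I).** On a very general fibre $F$, write $G|_F\equiv-cK_F$. Since $D_{\rm red}\le6D\le6\Lambda$, we have
$$0\le c\le(6-n)\lambda-1 .$$
So $n\le5$ and $c\le5-n$. Proposition 3.1 gives a rational curve $\nu$ through a very general point of $B$ with $\deg\nu^*G\le(5-n)(n+1)$.

The map $\Psi\circ\nu$ extends to $\mathbb P^1$. It defines a rank $n$ quotient bundle $\mathcal F$ of $V\otimes\mathcal O_{\mathbb P^1}$ with $\deg\mathcal F\le\deg\nu^*G$.

Let $\hat C\to\hat B$ be a lift of $\nu$ to a Galois cover. We claim that $\operatorname{Jac}(\hat C)\to A'$ is surjective. If not, Poincaré reducibility gives a homomorphism $A^r\to A$ that kills the image of $\operatorname{Jac}(\hat C)$ but does not kill $A'$. Compose it with $(P_1,\dots,P_r)$. Since $\operatorname{End}(A)$ is commutative, the result is equivariant, so it is a point of $E(K)$. This point is non-torsion and is constant on $\hat C$, contradicting Lemma 2.3.

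So $V\to H^0(\hat C,\Omega^1)$ is injective. An element of $V$ that vanishes in $\mathcal F$ restricts to zero on $\hat C$, so $V\to H^0(\mathcal F)$ is injective as well. Therefore
$$k\le n+(5-n)(n+1)=5+5n-n^2 .$$
With (9), this gives (i).

**Suppose $B$ is of type (II).** Then $G\equiv0$, so all Plücker coordinates are proportional and $\Psi$ is constant. The kernel of $V\otimes\hat K\to\Omega^1_{\hat K/\mathbb C}$ is thus spanned by elements of $V$, so it is zero. Hence $k=n$ and $r\le2n$.

The image of $\hat B$ in $A^r$ has dimension $n$, so it is a translate of $A'$. A generator of $\mu_m$ acts on this translate by an affine map whose linear part is a scalar different from 1. It therefore has a fixed point, which we take as the origin. We obtain an equivariant surjection $\hat B\to A'$, which gives (ii). ∎

## 6. Proofs of the theorems

*Proof of Theorem C.* If the rank is zero, every point of $E(K)$ is algebraic over $\mathbb C(f,g)$, and (a) holds. Otherwise pass to $E_0/K_0$ as in §2.3. Let $n_0\le n$ be the transcendence degree of $K_0$.

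In the situations of Proposition 4.1 and Proposition 5.1(i), we have $n_0\le10$ and
$$r\le9+10n_0-n_0^2=34-(n_0-5)^2\le R(n).$$
So (a) holds.

In the situation of Proposition 5.1(ii), (b) holds if $n_0\ge m$. If $n_0<m$, then $n_0\le5$ and $r\le10$, so (a) holds. ∎

In case (b), $A'$ carries a nonzero $\mu_m$-invariant holomorphic $m$-form. It descends to a holomorphic form on a resolution of $A'/\mu_m$, and then pulls back to any smooth projective model of $K$. This gives the following criterion.

> **(∗)** Case (b) does not occur if a smooth projective model of $K$ has no nonzero holomorphic forms of positive degree.

*Proof of Theorem A.* Let $E/K$ be the Jacobian of the generic fibre. A divisor $Z$ of degree $k>0$ on that fibre defines a dominant map to $E$, namely $x\mapsto[kx-Z]$. So $E$ satisfies (H).

A resolution of $X$ has no nonzero holomorphic $p$-forms for $0<p\le n$. In the Calabi–Yau case this follows from Hodge symmetry and the rationality of canonical singularities. In the rationally connected case it is standard.

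Thus $X$ dominates no complex elliptic curve, so $E$ is non-constant. Criterion (∗) applies, and Theorem C gives the bound. ∎

*Proof of Theorem B.* Choose a good model $\tilde B$ dominating $B$ and $B'$, with Weierstrass model $\pi:W\to\tilde B$. By [Ka], $kK_X\sim0$ for some $k>0$. Since $X$ is canonical, a generator of $\mathcal O_X(kK_X)$ gives a section of $\mathcal O_W(kK_W)$. By (3), its divisor is $\pi^*Q$ for an effective divisor $Q$ on $\tilde B$.

We claim that $Q$ is exceptional over $B$. Suppose instead that a component of $Q$ maps onto a divisor $Z\subset B$. Some prime divisor of $X$ dominates $Z$, and its centre on $W$ lies in $\pi^*Q$. Since $W$ is canonical, the generator vanishes along this prime divisor of $X$. This is a contradiction.

As $B\dashrightarrow B'$ extracts no divisor, $Q$ is also exceptional over $B'$.

Let $F$, $\tilde F$ and $W_F$ be the fibres of $B'$, $\tilde B$ and $W$ over a very general point of $U$. Then $W_F$ is canonical, and $kK_{W_F}$ is the pull-back of $Q|_{\tilde F}$. The divisor $Q|_{\tilde F}$ is effective and exceptional over $F$. So a resolution of $W_F$ has $\kappa_\sigma=0$, and the restricted curve $E_F/\mathbb C(F)$ satisfies (H).

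The variety $F$ is klt Fano, hence uniruled. Since $W_F$ is not uniruled, $E_F$ is non-constant. By Kawamata–Viehweg vanishing, rationality of klt singularities and Hodge symmetry, $\tilde F$ has no nonzero holomorphic forms of positive degree. Theorem C and (∗) give
$$\operatorname{rk}E_F(\mathbb C(F))\le R(\dim F).$$
Finally, independent rational sections of $X\to B$ remain independent on a very general $F$. ∎
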